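\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bC}{\mathbf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\bd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title[Singularities of the surface diffusion flow]{Stable singularities and catenoidal pinch-off for the surface diffusion flow}
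\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in $\R^N$ and in the flat torus $\T^N$ with $N\ge8$, the surface diffusion flow becomes singular in finite time for an open set of smooth embedded initial data. No symmetry is assumed, and the singularity is modelled on a minimizing quadratic cone. In every dimension $N\ge3$ we also construct embedded spheres which pinch off along a catenoid while their mean curvature stays uniformly Lipschitz. For $N=3$ this disproves a conjecture of Wheeler.
\vskip5pt\noindent
\textsc{Keywords}: Geometric evolutions; surface diffusion; singularities; minimal cones.
\vskip5pt\noindent
\textsc{AMS subject classifications}: 53E40; 35B44; 35B35; 53A10.
\end{abstract}

\tableofcontents

\section*{Introduction}

In this paper we show that the surface diffusion flow forms singularities in finite time in every dimension $N\ge3$, and that for $N\ge8$ it does so for an open set of smooth initial data.

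The flow was introduced by Mullins \cite{Mul} to describe the transport of mass along a solid interface. It moves the boundary $M_t=\bd E_t$ of a subset of $\R^N$, or of the flat torus $\T^N$, with outer normal velocity
\begin{equation}\label{sdf}
V=\D H\quad\text{on }M_t,
\end{equation}
where $H$ is the mean curvature and $\D$ is the Laplace--Beltrami operator. Volume and perimeter satisfy
\[
\frac{\ud}{\ud t}|E_t|=0,\qquad \frac{\ud}{\ud t}P(E_t)=-\int_{M_t}|\n H|^2 ,
\]
and \eqref{sdf} is formally the $H^{-1}$-gradient flow of the perimeter. Smooth data generate a unique smooth solution for a short time \cite{EMS}. This solution may lose embeddedness \cite{MS}, but it then continues as a flow of immersions. By a \emph{singularity} we always mean a blow-up of the second fundamental form $A$.

Global existence is known near stable equilibria. It was proved near spheres in \cite{EMS,Whe12} and near strictly stable subsets of $\T^3$ in \cite{AFJM}. De Gennaro, Diana, Kubin and Kubin \cite{DDKK} proved it in every dimension for data that are $C^{1,1}$-close to a strictly stable subset of $\T^N$; see also \cite{DFM}. These results leave open whether closeness to an equilibrium is really needed, or whether almost every smooth datum has a global solution.

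Much less is known about singularities. They occur for immersed plane curves \cite{Chou}. For surfaces, a self-similar conical pinch-off was found numerically in \cite{WMVD,BBW}. The first rigorous examples of closed surfaces with a finite-time singularity are due to Wheeler \cite{Whe26}. They are surfaces of revolution in $\R^3$, their profile is obtained by a computer-assisted argument, and they form a family of finite codimension within the symmetric class. Stability on an open set of data, and under perturbations breaking the symmetry, is left open there. Wheeler also conjectures that if a closed surface in $\R^3$ stays embedded up to a finite singular time, then the $L^2$ norm of the trace-free part of $A$ diverges in every ball around a singular point. To our knowledge, no singular flow of closed hypersurfaces was known in $\R^N$ for $N\ge4$, and no open set of singular data was known for any $N\ge3$.

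To state our result we set $n=N-1$. For $N\ge8$ we write $n-1=k+l$ with $|k-l|\le1$ and consider the area-minimizing cone
\[
\bC=\{(x',x'')\in\R^{k+1}\times\R^{l+1}:\ l|x'|^2=k|x''|^2\}.
\]
For $N=8$ this is the Simons cone. Each side of $\bC$ is foliated by the dilations of a smooth minimal hypersurface $S_\pm$.

\begin{theorem}\label{main}
The following statements hold both in $\R^N$ and in $\T^N$.
\begin{itemize}
\item[(i)] Let $N\ge8$. There is a set $\mathcal O$ of smooth closed embedded hypersurfaces, open in the $C^\infty$ topology and containing strictly star-shaped spheres, such that every flow starting in $\mathcal O$ has a finite maximal time $T$ and is embedded on $[0,T)$. Moreover
\[
\sup_{t<T}\|H\|_{L^{3n}(M_t)}<\infty,\qquad \max_{M_t}|A|\ge c\,(T-t)^{-4/13}\quad\text{for $t$ close to $T$}.
\]
As $t\to T$, $M_t$ converges to a hypersurface with exactly one singular point, smoothly away from that point. Every tangent cone at that point is congruent to $\bC$. The rescalings of $M_t$ by $\max|A|$, around points of maximal curvature, subconverge to hypersurfaces congruent to dilations of $S_\pm$.
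\item[(ii)] Let $N\ge3$. There is a smooth embedded sphere whose flow has a finite maximal time $T$, is embedded on $[0,T)$, and satisfies
\[
\sup_{t<T}\Big(\max_{M_t}\big(|H|+|\n H|\big)+\int_{M_t}|A|^n\Big)<\infty .
\]
The flow has a neck of radius $a(t)\le C(T-t)^{1/2}$ centered at the origin, and $M_t/a(t)$ converges to a catenoid as $t\to T$. In particular, the conjecture of \cite{Whe26} is false.
\end{itemize}
\end{theorem}

Both singularities are of Type II, that is, faster than the self-similar rate $(T-t)^{-1/4}$. The construction in (i) is local, and this has the following consequence.

\begin{corollary}\label{cor}
Let $N\ge8$, let $E\subset\T^N$ be a smooth set with nonempty boundary, and let $\delta>0$. Then $\mathcal O$ can be chosen to contain a hypersurface $\bd E_0$, diffeomorphic to $\bd E$, with $|E_0|=|E|$ and
\[
|E_0\triangle E|+|P(E_0)-P(E)|+\dist_{\mathcal H}(\bd E_0,\bd E)<\delta .
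\]
\end{corollary}

Thus the $C^{1,1}$-closeness in \cite{DDKK} cannot be replaced by closeness in $L^1$, perimeter and Hausdorff distance, even for generic data with the right topology.

The main novelty of the proof is that it needs neither a singularity profile nor an expansion of the solution. We prove a subcritical estimate for $H$ which is independent of the size of the neck and holds on a time interval on which the neck is forced to close.

We now outline the argument. By the estimate, the flow looks at all small scales like a static minimal hypersurface. Conversely, on such a hypersurface the linearized flow satisfies a Liouville theorem, and this yields the estimate by a blow-up argument. In case (i) we start from a hypersurface which contains a tiny copy of $S_+$ and which, at larger scales, bends towards the other side of the cone. The linearized flow pushes it to that side. A barrier argument shows that a smooth flow cannot follow, because $S_+$ and $S_-$ fill in the link of $\bC$ in topologically different ways. Since $S_\pm$ are stable, no parameter has to be tuned, and so the conclusion holds on an open set. In case (ii) two sheets joined by a catenoid are pushed against each other. The catenoid has one unstable direction, which we remove by a shooting argument.

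We conclude by recalling where some of these ideas come from. Singularities modelled on minimal cones were first constructed by Vel\'azquez \cite{Vel} for the mean curvature flow, by tuning finitely many unstable modes with Wa\.zewski's topological principle. Our shooting argument is the simplest case of that principle. Weighted estimates obtained from blow-up and Liouville theorems appear in \cite{BK}, and Stolarski \cite{Sto} used them to bound the mean curvature of Vel\'azquez's solutions. We also rely on the rigidity of quadratic cones \cite{SS,ES}. We do not know whether an open set of singular data exists for $3\le N\le7$.

\section{Preliminary results}

The ambient space is $\R^N$ or $\T^N$, and we identify the two near the origin. Unless otherwise stated, $M=\bd E$ is a smooth closed embedded hypersurface, $\nu$ is its outer normal and $H=\operatorname{div}\nu$. We write
\[
L=\D+|A|^2,\qquad Q(f)=\int |\n f|^2-|A|^2f^2 .
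\]
We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The constants $c,C>0$ may change from line to line, and we pass to subsequences without relabelling.

A smooth datum generates a unique flow of immersions on a maximal interval $[0,T)$, which depends continuously on the datum on compact subintervals \cite{EMS}. If $T<\infty$, then $A$ or one of its derivatives is unbounded. Along the flow
\begin{equation}\label{lin}
\bd_tH=-L\D H ,
\end{equation}
and, as long as the flow is embedded, for every smooth compactly supported $\zeta$,
\begin{equation}\label{vol}
\frac{\ud}{\ud t}\int_{E_t}\zeta=\int_{M_t}H\D\zeta=\int_{M_t}H\big(\operatorname{div}_\tau D\zeta-H\,\bd_\nu\zeta\big).
\end{equation}

We use the monotonicity formula and Allard's theorems \cite{All} in the following form. Suppose that the areas of $M_j$ and the $L^{2n}$ norms of their mean curvatures are locally bounded. Then the area ratios of $M_j$ at small scales are bounded above and below, and a subsequence converges to an integral varifold, also in the local Hausdorff distance. Near a point where the limit is smooth with multiplicity one, the $M_j$ are single graphs, bounded in $C^{1,1/2}$ and converging in $C^1$.

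\begin{lemma}\label{reg}
Let the graph of a smooth function $u$ solve \eqref{sdf} over $B_2\times[t_0,0]\subset\R^n\times\R$, with $\|\n u(\cdot,t)\|_{C^{0,1/2}}\le K$. Assume either that $t_0\le-2$, or that $\|\n u(\cdot,t_0)\|_{C^i}\le K_i$ for all $i$. Then all derivatives of $\n u$ are bounded in $B_1\times[\max\{t_0,-1\},0]$ in terms of these constants.
\end{lemma}

\begin{proof}
The equation reads $\bd_tu+g^{ij}g^{kl}\bd_{ijkl}u=b(\n u,\n^2u,\n^3u)$, where $g$ is the metric of the graph. We claim that $\mu=|\n^2u|+|\n^3u|^{1/2}+|\n^4u|^{1/3}$ is bounded in a smaller cylinder. If not, we maximize the product of $\mu$ and the parabolic distance from the boundary, not counting the initial time in the second case. We obtain solutions and points at which $\mu=\mu_j\to\infty$, with $\mu\le2\mu_j$ in backward cylinders of radius $R_j/\mu_j$, cut at the initial time, where $R_j\to\infty$.

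Dilate space by $\mu_j$ and time by $\mu_j^4$. The new solutions have $\mu\le2$, with $\mu=1$ at the center, and $[\n u]_{C^{0,1/2}}\to0$. Their time derivatives are bounded, so $\n u$, $\n^2u$, $\n^3u$ are H\"older continuous in space and time. The Schauder estimates \cite{Sol}, in the interior or up to the initial time, bound $\n^4u$ in a H\"older space. By interpolation $\mu\to0$ at the center, a contradiction. The higher derivatives are now bounded by iterating the Schauder estimates.
\end{proof}

\begin{remark}\label{schauder}
In the situation of Lemma \ref{reg}, the equation $\bd_th=-L\D h$ becomes, in graph coordinates, a linear uniformly parabolic equation with smooth bounded coefficients and no term of order zero. Hence the derivatives of a solution $h$ in a smaller cylinder are bounded by $\sup|h|$, plus the norms of the initial datum if the cylinder meets the initial time. The derivatives of positive order are bounded in the same way by $\sup|\n h|$. Indeed, testing with a fixed bump function and integrating by parts shows that $\sup|\n h|$ controls the oscillation of $h$ in space and time.
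\end{remark}

\begin{lemma}\label{short}
Let $\Sigma=\bd E_*$ be compact, of finite area, and smooth away from the origin. Let $M_j(t)=\bd E_j(t)$, $0\le t\le\tau_j$, be embedded flows with $\tau_j\to0$ and $\|H\|_{L^{2n}}\le K$. Assume that $E_j(0)\to E_*$ in $L^1$, that $P(E_j(0))\to P(E_*)$, and that $M_j(0)\to\Sigma$ smoothly away from the origin. Then, for any $t_j\le\tau_j$, $M_j(t_j)\to\Sigma$ as varifolds, and smoothly away from the origin.
\end{lemma}

\begin{proof}
By \eqref{vol}, $E_j(t_j)\to E_*$ in $L^1_{\rm loc}$. The perimeter decreases along the flow and is lower semicontinuous, so $P(E_j(t_j))\to P(E_*)$. Reshetnyak's theorem gives the varifold convergence. As $t_j$ is arbitrary, Allard's theorem applies uniformly on $[0,\tau_j]$, and we conclude by Lemma \ref{reg}.
\end{proof}

\subsection{Hypersurfaces close to a quadratic cone}\label{cones}

Let $N\ge8$. We denote by $\Omega_+$ and $\Omega_-$ the components of $\R^N\setminus\bC$ which meet $\R^{k+1}\times\{0\}$ and $\{0\}\times\R^{l+1}$, respectively. We orient $\bC$ by the normal pointing into $\Omega_+$, and on $\bC$ we write $r=|x|$. Then $|A|^2=(n-1)r^{-2}$ and
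\[
Lr^w=(w-\gamma)(w-\gamma')\,r^{w-2},\qquad\text{where}\quad\gamma'\le-3<-2\le\gamma<-1
\]
are the roots of $w^2+(n-2)w+n-1$. We fix
\[
\beta=-\tfrac14,\qquad p=2+\beta=\tfrac74 .
\]

We recall some classical facts, see \cite{BDG,Law,HS} and \cite[Section 2]{ES}. The cone $\bC$ is strictly minimizing. There are smooth connected area-minimizing hypersurfaces $S_\pm\subset\Omega_\pm$, invariant under $O(k+1)\times O(l+1)$ and at distance one from the origin, whose dilations foliate $\Omega_\pm$. Outside a ball, $S_\pm$ is the normal graph over $\bC$ of $\pm f_\pm(r)$, where $f_\pm$ is asymptotic to a positive multiple of $r^\gamma$, together with its derivatives. The Jacobi field $|x\cdot\nu|$ is positive on $S_\pm$ and comparable to $|x|^\gamma$. We use the following theorem of Simon and Solomon \cite{SS}, in the form given by Edelen and Spolaor \cite{ES}.

\begin{theorem}\label{SS}
A stationary integral $n$-varifold in $\R^N$ which has $\bC$, with multiplicity one, as a tangent cone at infinity is congruent to $\bC$ or to a dilation of $S_\pm$, with multiplicity one.
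\end{theorem}

The stability of these hypersurfaces gives a Liouville theorem.

\begin{lemma}\label{liou}
Let $Y$ be $\bC\setminus\{0\}$ or a dilation of $S_\pm$. If $\bd_th=-L\D h$ on $Y\times(-\infty,0]$ and $|h|\le C|x|^\beta$, then $h=0$.
\end{lemma}

\begin{proof}
The interior estimates at scale $|x|$ give $|\n^i\bd_t^mh|\le C|x|^{\beta-i-4m}$. Let $w$ be a mollification of $h$ in time, with a kernel supported in the past, and let $v=\bd_t^mw$ with $4m>n$. For $|x|\le1$ we put the time derivatives on the kernel. This gives
\[
|\n^i\bd_t^{m'}v|\le C|x|^{\beta-i}(1+|x|)^{-4m}\qquad\text{for all }i,m'.
\]
Since $n-6+2\beta>0$, we have $\n\D v\in L^2$ and $\D v/|x|\in L^2$, and the integrations by parts below produce no term at the vertex or at infinity. The function $F(t)=\int_Y|\n v|^2$ is bounded, and
\[
F'=-2\int_Y\D v\,\bd_tv=-2Q(\D v)\le0,\qquad
F''=4\int_YL\D v\;\D\bd_tv=4\int_Y|\n\bd_tv|^2\ge0 .
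\]
A bounded, convex and nonincreasing function on $(-\infty,0]$ is constant. Hence $\bd_tv=0$, so that $w$ is a bounded polynomial in $t$. Therefore $w$, and then $h$, does not depend on $t$.

It follows that $L\D h=0$ with $|\D h|\le C|x|^{\beta-2}$. Let $J$ be the positive Jacobi field $|x\cdot\nu|$ if $Y$ is smooth, and $r^\gamma+r^{\gamma'}$ on the cone. Since $\gamma'<\beta-2<\gamma$, the quotient $\D h/J$ tends to zero at every end of $Y$, and it vanishes by the maximum principle. So $h$ is harmonic. The same argument, with the harmonic function $1$ or $1+r^{2-n}$ in place of $J$, gives $h=0$.
\end{proof}

A solution which vanishes at an initial time can be extended by zero to earlier times. Thus Lemma \ref{liou} also gives uniqueness for the Cauchy problem in the class $|h|\le C|x|^\beta$. The next lemma, proved in the Appendix, provides the solution which drives the singularity.

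\begin{lemma}\label{selfsim}
There is a radial solution $U$ of $\bd_tU=-\D LU$ on $(\bC\setminus\{0\})\times(0,\infty)$ such that $|LU|\le Cr^\beta$, $U(\cdot,t)\to-r^p$ in $C^\infty_{\rm loc}$ as $t\to0$, and
\[
U(r,1)=-c_*r^\gamma+O(r^p)\quad\text{as }r\to0,\qquad\text{with }c_*>0.
\]
\end{lemma}

We call \emph{model} a hyperplane, or a hypersurface $Y$ congruent to $\bC$ or to a dilation of $S_\pm$, always with multiplicity one. We let $d_Y(y)$ be the distance of $y$ from the center of $Y$, with $d_Y=\infty$ for hyperplanes. The set $\cM$ of models containing the origin is compact with respect to a distance $\mathbf d$ inducing varifold convergence. The \emph{regularity scale} of a hypersurface $M$ is the $1$-Lipschitz function
\[
\rho(x)=\sup\{s\le1:\ M\cap B_s(x)\text{ lies in a $1$-Lipschitz graph over some hyperplane}\}.
\]

For the rest of this subsection we fix a compact hypersurface $\Sigma=\bd E_*$ which is smooth away from the origin and which, near the origin, is the normal graph of $-r^p$ over $\bC$, with $E_*$ on the side of $\Omega_-$. We set $K=\|H_\Sigma\|_{L^{2n}}+1$, which is finite. We denote by $\cC_\delta$ the class of all $M=\bd E$ with
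\[
\|H\|_{L^{2n}(M)}\le K,\qquad P(E)\le P(E_*)+\delta,\qquad\mathbf d(M,\Sigma)\le\delta .
\]

\begin{lemma}\label{struct}
There are $\delta,c,C>0$ such that the class $\cC=\cC_\delta$ has the following properties.
\begin{itemize}
\item[(a)] If $M_j\in\cC$, $x_j\in M_j$ and $r_j\to0$, then a subsequence of $(M_j-x_j)/r_j$ converges to a model $Y$. If points $y_j$ of the rescaled hypersurfaces converge to $y$, then the rescaled regularity scales $\tilde\rho_j=\rho/r_j$ satisfy
\begin{equation}\label{comp}
c\,d_Y(y)\le\liminf\tilde\rho_j(y_j)\le\limsup\tilde\rho_j(y_j)\le C\,d_Y(y).
\end{equation}
\item[(b)] Let $M\in\cC$ and let $z$ be a minimum point of $\rho$ on $M$. Then
\[
\rho(x)\ge c|x-z|\quad\text{on }M,\qquad \rho(z)\ge c\,(1+\max|A|)^{-1}.
\]
If an open ball of radius $s\le1$, disjoint from $M$, touches $M$ at $x$, then $\rho(x)\ge cs$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We claim that there is $\eta>0$ with the following property. If $Y$ is a stationary integral varifold with bounded area ratios, $0\in\operatorname{spt}Y$, and $\mathbf d(Y/R,\cM)\le\eta$ for all $R\ge1$, then $Y\in\cM$.

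Consider first a sequence of stationary integral cones whose distance from $\cM$ tends to zero. It subconverges to a hyperplane or to a rotation of $\bC$, and by Allard's theorem the links converge smoothly. All Jacobi fields of the limit link in the sphere are generated by rotations. So the cones are eventually rotations of the limit, by the implicit function theorem (see \cite{AA}). Hence, for $\eta$ small, a tangent cone of $Y$ at infinity is a hyperplane or a rotation of $\bC$. The claim follows from the monotonicity formula in the first case and from Theorem \ref{SS} in the second.

\step2 All blow-up limits of $\Sigma$, also around moving points, are models. So there is $r_*>0$ such that $\mathbf d((\Sigma-x)/r,\cM)<\eta/2$ for $x\in\Sigma$ and $r\le r_*$. We claim that, for $\delta$ small,
\begin{equation}\label{allscales}
\mathbf d((M-x)/r,\cM)<\eta\qquad\text{for all }M\in\cC_\delta,\ x\in M,\ r\le r_* .
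\end{equation}
Otherwise we find $M_j\to\Sigma$, points $x_j\in M_j$ and largest radii $r_j\le r_*$ at which \eqref{allscales} fails. Necessarily $r_j\to0$. The mean curvature of $(M_j-x_j)/r_j$ has $L^{2n}$ norm at most $Kr_j^{1/2}$. Hence the limit satisfies the assumptions of Step 1, but it has distance at least $\eta$ from $\cM$. This contradiction proves \eqref{allscales}.

The convergence in (a) follows from \eqref{allscales} and Step 1. The lower bound in \eqref{comp} follows from Allard's theorem. For the upper bound, note that being contained in a $1$-Lipschitz graph is preserved by Hausdorff limits. The set $\bC\cap B_1$ is not contained in a graph, so $S_\pm\cap B_R$ is not contained in a $1$-Lipschitz graph for $R$ large.

\step3 We prove (b). If the first inequality fails for all $\delta$ and $c$, there are $M_j\to\Sigma$ with $\rho(z_j)\le\rho(x_j)=o(|x_j-z_j|)$. By Allard's theorem both points tend to the origin. We blow up at scale $|x_j-z_j|$. By \eqref{comp}, two distinct points are then the center of the limit model, which is impossible.

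If the second or the third inequality fails, we blow up at the point in question at scale $\rho$. By \eqref{comp} the limit is not a hyperplane. However, it is flat in the first case and it lies in a half-space in the second, and no other model has either property.
\end{proof}

\begin{lemma}\label{static}
Let $M_j(t)\in\cC$, $0\le t\le\tau_j$, be flows whose initial data satisfy
\begin{equation}\label{init}
\sup_j\ \sup_{M_j(0)}\big(\rho^{1+i}|\n^iA|+\rho^{i-\beta}|\n^iH|\big)<\infty\qquad\text{for every }i\ge0 .
\end{equation}
Let $t_j\in[0,\tau_j]$, $r_j\to0$ and $\dist(x_j,M_j(t_j))=O(r_j)$. Then a subsequence of the flows $(M_j(t_j+r_j^4t)-x_j)/r_j$ converges to a model $Y$ which does not depend on $t$. The convergence is smooth on compact subsets of the regular part of $Y$, uniformly on bounded time intervals and up to the initial time.
\end{lemma}

\begin{proof}
The rescaled mean curvatures tend to zero in $L^{2n}$. By \eqref{vol}, the rescaled sets have the same $L^1_{\rm loc}$ limit along every bounded sequence of rescaled times. The convergence in Lemma \ref{struct}(a) has multiplicity one, so the limit model is the boundary of this limit set and does not depend on the sequence of times. We conclude by Allard's theorem and Lemma \ref{reg}, using \eqref{init} and \eqref{comp} at the initial time.
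\end{proof}

\subsection{The linearized flow on the catenoid}

Let $N\ge3$. We write $x=(x',z)\in\R^n\times\R$ and $r=|x'|$. A set or a function is called \emph{symmetric} if it is invariant under the orthogonal maps of $x'$ and under $z\mapsto-z$. Let $\mathbf K$ be the symmetric catenoid whose waist has radius one. The symmetric Jacobi fields on $\mathbf K$ solve a second order ODE and are even, so they are the multiples of $x\cdot\nu$. This field changes sign on each half of $\mathbf K$ and does not tend to zero at infinity.

\begin{lemma}\label{cat}
There are $\sigma>0$ and a smooth nonconstant symmetric function $\varphi$ on $\mathbf K$, rapidly decreasing with all its derivatives, such that $L\D\varphi=-\sigma\varphi$ and the following holds. Every symmetric solution of $\bd_th=-L\D h$ on $\mathbf K\times(-\infty,0]$ with bounded gradient has the form $h=\kappa e^{\sigma t}\varphi+\kappa'$, with $\kappa,\kappa'\in\R$.
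\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of symmetric functions with $\n h\in L^2$, modulo constants, normed by $\|\n h\|_{L^2}$. On the dense subspace where $\D h\in H^1$ consider the form $q(h)=Q(\D h)$. Since $\|\D h\|_{L^2}^2\le\|\n h\|_{L^2}\|\n\D h\|_{L^2}$, this form is closed and bounded below. The associated self-adjoint operator is $L\D$.

The last component of $\nu$ is a Jacobi field without zeros off the waist. Hence $Q\ge0$ on functions vanishing on the waist, and $q\ge0$ on a subspace of codimension one. On the other hand $x\cdot\nu$ changes sign, so $Q(V)<0$ for some symmetric $V\in C^\infty_c$. Subtracting a distant bump of width $R$ and height $O(R^{-n})$, with $R$ large, we may assume that $\int V=0$. Then $V=\D h$ with $\n h$ compactly supported. Thus the infimum $-\sigma$ of $q$ on the unit sphere of $\mathcal H$ is negative. It is attained, because $A\to0$ at infinity. Therefore $-\sigma$ is a simple eigenvalue and the rest of the spectrum lies in $[0,\infty)$. Adding a constant to the eigenfunction $\varphi$, we get $L\D\varphi=-\sigma\varphi$, and $\n\varphi$ is bounded by elliptic regularity.

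By Remark \ref{schauder} at scale $|x|$, every solution $h$ as in the statement satisfies
\[
|\n^i\bd_t^mh|\le C|x|^{1-i-4m}\qquad\text{for }i+m\ge1 .
\]
For $h=e^{\sigma t}\varphi$ this gives the decay of $\varphi$. In general, for $m$ large, $\bd_t^mh$ is a bounded ancient solution in $\mathcal H$. By the spectral theorem, $\bd_t^{m+1}h$ is a multiple of $e^{\sigma t}\varphi$. After subtracting $\kappa e^{\sigma t}\varphi$ from $h$, the gradient $\n h$ is a bounded polynomial in $t$, hence independent of $t$. Then $\bd_th$ is constant in space and decays, so it vanishes. Now $\D h$ is a decaying symmetric Jacobi field, so $\D h=0$. Finally, a symmetric harmonic function is constant.
\end{proof}

\section{Formation of singularities}

\subsection{Stable singularities}

Let $N\ge8$, and let $\Sigma$, $K$ and $\cC$ be as in Subsection \ref{cones}. We first isolate the properties of the initial data that we need.

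\begin{definition}
A sequence $M_j=\bd E_j$ is \emph{well prepared} at the scales $\lambda_j\to0$ if it satisfies \eqref{init} and the following conditions, where $\e_j=\lambda_j^{p-1}$.
\begin{itemize}
\item[(P1)] $E_j\to E_*$ in $L^1$, $P(E_j)\to P(E_*)$, $\|H_{M_j}\|_{L^{2n}}\to\|H_\Sigma\|_{L^{2n}}$, and $M_j\to\Sigma$ smoothly away from the origin.
\item[(P2)] In every annulus centered at the origin, $M_j/\lambda_j$ is eventually the normal graph over $\bC$ of a function $u_j$, and $u_j/\e_j\to-r^p$ smoothly.
\item[(P3)] $E_j$ contains the closed disc of radius $\lambda_j$ in $\{0\}\times\R^{l+1}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop}
Let $M_j$ be well prepared. For $j$ large, the flow $M_j(t)$ starting from $M_j$ has maximal time $T_j\le\lambda_j^4$ and has all the properties listed in Theorem \ref{main}(i).
\end{proposition}

\begin{proof}
Let $\tau_j$ be the supremum of the times $t<\min\{T_j,2\lambda_j^4\}$ such that on $[0,t]$ the flow is embedded and $\|H\|_{L^{2n}}\le K$. By Lemma \ref{short}, $M_j(t)\in\cC$ for $t<\tau_j$ and $j$ large.

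\step1 We prove that there is $C_0$ such that, for $j$ large,
\begin{equation}\label{key}
|H|\le C_0\,\rho^\beta\quad\text{on }M_j(t),\qquad 0\le t<\tau_j .
\end{equation}
Otherwise there are $\tau_j'<\tau_j$ such that the supremum $m_j$ of $\rho^{-\beta}|H|$ over $[0,\tau_j']$ tends to infinity. Choose $(x_j,t_j)$ at which $\rho^{-\beta}|H|\ge m_j/2$, and let $r_j$ be the value of $\rho$ there. By Lemma \ref{short} we have $x_j\to0$, and thus $r_j\to0$.

We apply Lemma \ref{static}. By \eqref{comp}, the limit $Y$ is not a hyperplane and the origin is a regular point of $Y$. On the rescaled flows, the functions $h_j=H/(m_jr_j^\beta)$ solve \eqref{lin}, and for $t\le0$
\[
|h_j|\le\tilde\rho_j^{\,\beta},\qquad |h_j(0,0)|\ge\tfrac12 .
\]
By \eqref{init}, their initial data tend to zero smoothly on compact subsets of the regular part. By Remark \ref{schauder}, the $h_j$ converge to a solution $h$ on the regular part of $Y$, with $|h|\le Cd_Y^\beta$ and $h(0,0)\ne0$. Either $h$ is ancient, or it vanishes at a finite initial time, possibly equal to $0$. Both cases contradict Lemma \ref{liou}.

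\step2 We show that $\tau_j=\min\{T_j,2\lambda_j^4\}$ for $j$ large. By \eqref{key} and Lemma \ref{struct}(b) we have $|H|\le C|x-z|^{-1/4}$, with $z$ depending on $t$. The bound on the area ratios then gives
\begin{equation}\label{L3n}
\|H\|_{L^{3n}(M_j(t))}\le C\qquad\text{for }t<\tau_j .
\end{equation}
Together with Lemma \ref{short}, this implies that $\|H\|_{L^{2n}}\to\|H_\Sigma\|_{L^{2n}}=K-1$, uniformly on $[0,\tau_j)$. Moreover, if $\tau_j<T_j$, then $A$ is bounded on $[0,\tau_j]$, and $\rho$ is bounded below on $[0,\tau_j)$ by Lemma \ref{struct}(b). So $M_j(\tau_j)$ is still locally a single graph, and it is embedded. Thus neither of the two conditions defining $\tau_j$ can fail first.

\smallskip
In Steps 3--5 we assume by contradiction that $T_j>\lambda_j^4$ along a subsequence. We consider the flows $\tilde M_j(t)=M_j(\lambda_j^4t)/\lambda_j$ for $t\in[0,1]$, and we denote by $\tilde E_j(t)$ the enclosed sets.

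\step3 We identify the linearization. By Lemma \ref{static}, (P2) and (P3), the flows converge to $\bC$ and the sets converge to $\Omega_-$. So, in any annulus, $\tilde M_j(t)$ is the graph of a function $u_j(\cdot,t)$ tending to zero smoothly. After rescaling, \eqref{key} reads
\begin{equation}\label{key2}
|\tilde H_j|\le C_0\,\e_j\,\tilde\rho_j^{\,\beta}.
\end{equation}
By Remark \ref{schauder}, $\tilde H_j/\e_j$ converges smoothly to a solution $h$ of $\bd_th=-L\D h$ with $|h|\le Cr^\beta$. By (P2) its initial datum is $Lr^p$. The uniqueness given by Lemma \ref{liou} yields $h=-LU$. Integrating \eqref{sdf} in time, we obtain
\begin{equation}\label{limU}
u_j(\cdot,1)/\e_j\to U(\cdot,1)\qquad\text{locally uniformly on }\bC\setminus\{0\}.
\end{equation}

\step4 We show that, for every $r_1\in(0,1/10)$ and $j$ large,
\begin{equation}\label{meets}
\tilde M_j(1)\cap\overline B_{r_1}\cap\Omega_+\ne\emptyset .
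\end{equation}
Let $D_+\subset\R^{k+1}\times\{0\}$ and $D_-\subset\{0\}\times\R^{l+1}$ be the closed discs of radius $r_1$. They meet transversally, at the origin only. By Step 3, for all $t\in[0,1]$ the sphere $\bd D_-$ lies in the interior of $\tilde E_j(t)$, and $\bd D_+$ lies in its exterior. Since the flow is smooth and embedded, it is induced by an ambient isotopy $\Phi_t$ which fixes $\bd D_-$.

By (P3) we have $\Phi_t(D_-)\subset\tilde E_j(t)$, so these discs never meet $\bd D_+$. Their intersection number with $D_+$ is therefore constant and nonzero. Hence $D_+$ meets $\tilde E_j(1)$, and so it meets $\tilde M_j(1)$. This gives \eqref{meets}, unless the intersection point is the origin. In that case the tangent hyperplane contains a nonzero vector of $\R^{k+1}\times\{0\}$, and \eqref{meets} holds as well.

\step5 We contradict \eqref{meets} with a barrier. Orient $S_+$ so that $J=x\cdot\nu>0$. There is a smooth function $\psi\ge0$ on $S_+$ with
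\[
L\psi=|x|^\beta,\qquad |\n^i\psi|\le C_i|x|^{p-i}.
\]
Indeed, let $s$ be the distance in $S_+$ from the sphere $S_+\cap(\R^{k+1}\times\{0\})$, and let $\omega(s)\ud s$ be the area element. Since $L(Jv)=J^{-1}\operatorname{div}(J^2\n v)$, we can take $\psi=Jv$ with
\[
v(0)=0,\qquad v'(s)=\frac1{\omega J^2}\int_0^s\omega J|x|^\beta .
\]
The bounds follow from $\omega\approx|x|^{n-1}$ and $J\approx|x|^\gamma$ for large $s$, and from elliptic estimates.

Let $W=\bigcup_{\mu\ge1}\mu S_+$ and fix $\Lambda>0$. For $\mu>0$ we let $W_\mu$ be the closed region obtained from $\mu W$ by moving its boundary in the direction $-\nu$ by $\Lambda\e_j\mu^p\psi(x/\mu)$. We only consider $W_\mu$ inside $B_1$. There the displacement is $O(\Lambda\e_j)$ in the scale invariant $C^2$ norm. Hence, for $j$ large depending on $\Lambda$, and for all $\mu$, we have:
\begin{itemize}
\item the mean curvature of $\bd W_\mu$ with respect to $\nu$ is at least $\frac12\Lambda\e_j|x|^\beta$;
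\item every $y\in\bd W_\mu$ is touched by a ball of radius $c_1|y|$ contained in $W_\mu$;
\item $\dist(x,\Omega_+)\le C_1\Lambda\e_j|x|^p$ for $x\in W_\mu$.
\end{itemize}
Here $c_1$ and $C_1$ do not depend on $\Lambda$. By Lemma \ref{selfsim}, we can choose $r_1$ so small that $U(r,1)<-4C_1\Lambda r^p$ for $r\le4r_1$. By \eqref{limU} and the third property, $\tilde M_j(1)$ meets no $W_\mu$ in the annulus $\{r_1\le|x|\le3r_1\}$.

By \eqref{meets}, $W_\mu$ meets $\tilde M_j(1)\cap\overline B_{r_1}$ for small $\mu$, while it does not for large $\mu$. For the largest $\mu$ for which they meet, $\tilde M_j(1)\cap B_{3r_1}$ is disjoint from the interior of $W_\mu$ and touches $\bd W_\mu$ at a point $y\in B_{r_1}$. The comparison of mean curvatures gives
\[
|\tilde H_j(y)|\ge\tfrac12\Lambda\e_j|y|^\beta .
\]
On the other hand, the second property and Lemma \ref{struct}(b) give $\tilde\rho_j(y)\ge c|y|$. So $|\tilde H_j(y)|\le C_2\e_j|y|^\beta$ by \eqref{key2}, with $C_2$ independent of $\Lambda$. For $\Lambda=4C_2$ we have a contradiction. Hence $T_j\le\lambda_j^4$, and the flow is embedded and satisfies \eqref{key} and \eqref{L3n} on $[0,T_j)$.

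\step6 We fix a large $j$, drop it from the notation, and describe the singularity. Lemma \ref{static} applies to the constant sequence given by this flow. We claim that on $[0,T)$
\begin{equation}\label{der}
|\n^iA|\le C_i\rho^{-1-i},\qquad|\n^iH|\le C_i\rho^{\beta-i}.
\end{equation}
If the first bound fails along a sequence of points, we blow up at the scale $|\n^iA|^{-1/(1+i)}=o(\rho)$. The limit is a hyperplane by \eqref{comp}, which contradicts the smooth convergence. The second bound follows from the first where $\rho$ is bounded below. Elsewhere it follows from \eqref{key} and Remark \ref{schauder}, by blowing up at scale $\rho$.

Let $\kappa(t)=1+\max|A|$, and let $z(t)$ be a minimum point of $\rho$. By \eqref{der} and Lemma \ref{struct}(b), $\kappa(t)$ is comparable to $1/\rho(z(t))$, and it is unbounded because $T$ is maximal. Moreover
\[
\big|\bd_t|A|\big|\le C\big(|\n^2V|+|A|^2|V|\big)\le C\kappa^{4-\beta}.
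\]
Integrating, we find $\kappa(t)\ge c(T-t)^{-1/(3-\beta)}=c(T-t)^{-4/13}$. By Lemma \ref{struct}(a), the blow-ups at points of maximal curvature, at scale $1/\kappa$, are smooth models which are not flat. So they are congruent to dilations of $S_\pm$.

By \eqref{vol}, $E_t$ has a limit $E_T$ as $t\to T$. Let $z(t_i)\to z$ with $t_i\to T$. Lemma \ref{struct}(b) and \eqref{der} show that $M_{t_i}\to\bd E_T$, smoothly and with multiplicity one away from $z$. A tangent cone of $\bd E_T$ at $z$ is a model, by Lemma \ref{struct}(a) and a diagonal argument. It is not a hyperplane, since otherwise $\rho(z(t_i))$ would be bounded below by Allard's theorem. Hence it is congruent to $\bC$, and $z$ is the only singular point of $\bd E_T$. In particular $z$ does not depend on the sequence $t_i$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and of Corollary \ref{cor}]
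Let $r_0$ be so small that $\Sigma$ is the graph of $-r^p$ for $r\le3r_0$. Let $R$ be so large that $S_+$ is the graph of $f_+$, with small slope, for $r\ge R$. For small $a>0$ we define $M^a$ to be $aS_+$ in the region $r\le Ra$, to be $\Sigma$ beyond $r=2r_0$, and in between to be the normal graph over $\bC$ of
\[
w_a(r)=\chi(r/r_0)\,af_+(r/a)-\big(1-\chi(r/(Ra))\big)r^p .
\]
The graph of $af_+(r/a)$ is minimal. Therefore, uniformly in $a$,
\[
|\n^iA|\le C_i|x|^{-1-i},\qquad|\n^iH|\le C_i|x|^{\beta-i}\qquad\text{on }M^a .
\]
Moreover $\rho(0)\le Ca$ and $|x|\ge a/2$ on $M^a$, so that $\rho\le C|x|$. This gives \eqref{init} as $a\to0$, while (P1) and (P3) are clear. We take $\lambda=\sqrt a$. After rescaling by $\lambda$, the first term of $w_a$ is $O(\lambda^{1-\gamma})=o(\lambda^{p-1})$ on annuli, which gives (P2). Thus $M^{a_j}$ is well prepared whenever $a_j\to0$.

The same is true for every sequence $M_j$ such that $M_j$ is close enough to $M^{a_j}$ in $C^j$. Let $\mathcal O$ be the interior of the set of data whose flow has the properties in (i). If $M^{a_j}\notin\mathcal O$ along a sequence $a_j\to0$, we could choose such $M_j$ without these properties, contradicting Proposition \ref{prop}. Hence $M^a\in\mathcal O$ for all small $a$.

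The graph of $-r^p$ is a radial graph over a neighborhood of the boundary in $\Omega_-\cap\bd B_1$. Extending its radial function smoothly and positively to all of $\Omega_-\cap\bd B_1$, we obtain a set $E_*$ with $x\cdot\nu>0$ on $\Sigma\setminus\{0\}$, and with diameter and perimeter as small as we wish. On the graph of $w_a$ the sign of $x\cdot\nu$ is that of $w_a-rw_a'$, which is positive for small $a$. So $M^a$ is a strictly star-shaped sphere, and (i) is proved.

For the corollary, we place a very small such set outside $E$, close to $\bd E$, and join it to $E$ by a thin tube attached away from the vertex. We use the result as $E_*$. Then $M^a$ is the connected sum of $\bd E$ with a sphere. We correct the volume of $E_*$, and then that of $M^a$, by small deformations supported away from the vertex. The second correction tends to zero smoothly as $a\to0$, so the sequence is still well prepared.
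\end{proof}

\subsection{Catenoidal pinch-off}

We now prove the second part of the main theorem. All the flows considered here stay in an arbitrarily small ball, so we may work in $\R^N$. We regard the function $\varphi$ of Lemma \ref{cat} as a smooth function of $r\ge1$. We fix $R_*>1$ with $\varphi'(R_*)\neq0$, and we normalize $\varphi$ so that $\varphi'(R_*)=1$.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
\textbf{Step 1.} We begin with some facts on necks. Consider a symmetric sphere generated by a curve $(r,z)$ with unit tangent $(\cos\theta,\sin\theta)$, which starts from the \emph{waist} $(a,0)$ with $\theta=\pi/2$. Then $\nu=(\sin\theta,-\cos\theta)$ and $H=\theta'+(n-1)\sin\theta/r$.

Fix a small $r_0$. We say that the sphere \emph{has a neck} if $a\le r_0/(2R_*)$ and $|H-n|\le1$ on the initial arc where $r\le r_0$. Since $(r^{n-1}\sin\theta)'=Hr^{n-1}r'$, this arc is then the graph of an increasing function $z(r)$, $a\le r\le r_0$, with
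\begin{equation}\label{force}
r^{n-1}\sin\theta=a^{n-1}+\int_a^rH\,s^{n-1}\ud s .
\end{equation}
In particular $\sin\theta=(a/r)^{n-1}+O(r-a)$, the arc has length at most $Cr$ up to the radius $r$, and
\begin{equation}\label{Aneck}
|A|\le C\big(1+a^{n-1}r^{-n}\big).
\end{equation}

Let $Z(R;a,c)$ be the height $z(R)$ when $H$ is a constant $c\in[n-1,n+1]$. We claim that there is $\ell>1$ such that, for $a$ small and $\ell a\le R\le r_0$,
\begin{equation}\label{Z}
0\le\bd_cZ\le CR^2,\qquad \bd_aZ\ge\frac1C\Big(1+a^{n-2}\int_{\ell a}^Rr^{1-n}\ud r\Big).
\end{equation}
Indeed $Z=\int_a^Rg(y)\ud r$, where $g(y)=y/\sqrt{1-y^2}$ and $y=\sin\theta$ is given by \eqref{force}. The integral over $[a,\ell a]$ equals $a\Phi(ac)$, where $\Phi$ is smooth and $\Phi(0)=\int_1^\ell g(s^{1-n})\ud s$. On $[\ell a,R]$ we have $1\le g'(y)\le C$. This gives the first bound, and
\[
\bd_aZ=\Phi(0)-\ell g(\ell^{1-n})+O(a)+a^{n-2}(n-1-ca)\int_{\ell a}^Rg'(y)\,r^{1-n}\ud r .
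\]
The claim follows, because $\Phi(0)>\ell g(\ell^{1-n})$ for $\ell$ large.

By \eqref{force}, $z(R)$ is monotone in $H$. So, if $|\n H|\le m$ and $c$ is the value of $H$ on the waist,
\begin{equation}\label{zZ}
|z(R)-Z(R;a,c)|\le CmR^3 .
\end{equation}

\step2 We choose the initial data. Let $\Sigma$ be a symmetric union of two embedded spheres, smooth away from the origin and meeting $\{z=0\}$ only there. We require that in the cylinder $\{r\le2r_0,\ |z|\le r_0\}$ it is generated by the solution of \eqref{force} with $a=0$ and $H=n+r$. For $\alpha>0$ small and $\vartheta\in[-1,1]$, we consider the neck with waist $\alpha$ and mean curvature
\begin{equation}\label{H0}
H_0(r)=n+\vartheta\alpha\,\varphi(r/\alpha)+r\big(1-\chi(r/\sqrt\alpha)\big),\qquad\alpha\le r\le2r_0 .
\end{equation}
We glue it to $\Sigma$ over $r_0\le r\le2r_0$ with a fixed cut-off function. The resulting embedded spheres depend continuously on $\vartheta$. As $\alpha\to0$ they converge to $\Sigma$ in area, and smoothly away from the origin. On the neck, $|\n^iA|\le C_ir^{-1-i}$ and $|\n^{i+1}H|\le C_ir^{-i}$, uniformly in $\alpha$ and $\vartheta$.

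The corresponding flows are symmetric. As long as they have a neck, we let $a(t)$ be the radius of the waist, $c(t)$ the value of $H$ there, and
\[
b(t)=\bd_rH\big(R_*a(t),t\big).
\]
Note that $b(0)=\vartheta$. We call a flow \emph{controlled} on $[0,\tau]$ if $\tau\le\alpha$ and, on this interval, the flow is smooth and embedded, has a neck, and satisfies
\[
|H|\le\sup|H_\Sigma|+1,\qquad |b|\le1 .
\]

In Steps 3--5 we consider flows with $\alpha_j\to0$ which are controlled on $[0,\tau_j]$. By Lemma \ref{short} they converge to $\Sigma$, smoothly away from the origin and uniformly in time. In particular $a\to0$, and outside the neck the generating curves are smoothly close to that of $\Sigma$.

\step3 We describe the blow-up limits. Let $m_j\ge1$ be an upper bound for $|\n H|$ on $[0,\tau_j]$, and let $t_j\in[0,\tau_j]$. Let $R_j\to0$ be such that either $R_j=a(t_j)$ or $a(t_j)/R_j\to0$. We rescale space by $R_j$ around the origin and time by $R_j^4$ around $t_j$, and we set
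\[
h_j=\frac{H-c(t_j)}{m_jR_j}.
\]
By \eqref{force}, at any time at which $a/R_j$ has a finite limit, the rescaled hypersurfaces converge to the catenoid with that waist. If the limit is zero, they converge to the double plane $\{z=0\}$. By \eqref{vol}, the limit of the enclosed sets is the same along all bounded sequences of rescaled times. Since $a$ is continuous, $a/R_j$ tends to $1$ in the first case and to $0$ in the second, uniformly on bounded time intervals.

By \eqref{Aneck} and Lemma \ref{reg}, the flows converge smoothly to the static catenoid $\mathbf K$, or to the double plane away from the origin. By Remark \ref{schauder}, the $h_j$ converge smoothly, up to the initial time, to a symmetric solution $h$ of the linearized equation with $|\n h|\le1$.

In the case of the plane, we claim that
\begin{equation}\label{bih}
\bd_th+\D^2h=0\quad\text{in the sense of distributions in all of }\R^n .
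\end{equation}
Fix two rescaled times $s<t$, and denote by $[\,\cdot\,]$ the increment between them. Since $V=-\bd_tz\cos\theta$,
\begin{equation}\label{w}
\frac{[z](R_jr)}{m_jR_j^3}\longrightarrow w(r):=-\int_s^t\D h\qquad\text{smoothly for }r>0 .
\end{equation}
In particular $[z](R_j)=O(m_jR_j^3)$. Moreover $[c]=O(m_jR_j)$, because the $h_j$ are locally bounded. By \eqref{zZ} and \eqref{Z} it follows that
\[
[a]=O(m_jR_j^3)\quad\text{if }n\ge3,\qquad [a]=o(m_jR_j^3)\quad\text{if }n=2 .
\]
In both cases $[a^{n-1}-ca^n/n]=o(m_jR_j^{n+1})$. We extend $H$ by $c$ to $r<a$, take the increment of \eqref{force}, and divide by $m_jR_j^{n+1}$. In the limit
\[
r^{n-1}w'(r)=\int_0^r[h](\varrho)\,\varrho^{n-1}\ud\varrho .
\]
Hence $w$ is Lipschitz near the origin and $\D w=[h]$ in $\R^n$. The identity $w=-\int_s^t\D h$ also holds across the origin, because $w$ and $\n h$ are bounded there and $n\ge2$. This proves \eqref{bih}.

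By interior estimates and scaling, a radial ancient solution of \eqref{bih} with bounded gradient is constant. Extending by zero, we also see that solutions with bounded gradient are determined by their initial datum.

\step4 We prove that
\begin{equation}\label{lip}
|\n H|\le C\quad\text{on }[0,\tau_j].
\end{equation}
Suppose that $m_j=\max|\n H|\to\infty$. By Step 2 the maximum is attained on the neck, at a time $t_j$ and at a radius $r_j\to0$. We apply Step 3 with $R_j=r_j$ if $r_j/a(t_j)\to\infty$, and with $R_j=a(t_j)$ if this ratio is bounded. The limit $h$ is not constant in space at $t=0$. If it has a finite initial time, it is constant at that time, and we extend it by this constant. So we may assume that $h$ is ancient.

On the plane, this contradicts Step 3. On the catenoid, Lemma \ref{cat} gives $h=\kappa e^{\sigma t}\varphi+\kappa'$, with
\[
\kappa=\bd_rh(R_*,0)=\lim b(t_j)/m_j=0,
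\]
which is again a contradiction. This proves \eqref{lip}.

By \eqref{lip} and Step 2, $H-(n+r)\to0$ uniformly on the neck. Thus, for $\alpha$ small, the inequalities on $H$ and $a$ in the definition of a controlled flow are strict. Embeddedness cannot be lost either, since $z>0$ on the neck away from the waist, and the rest of the hypersurface is close to $\Sigma$. In conclusion, \emph{for $\alpha$ small a flow stays controlled as long as it exists, $t\le\alpha$ and $|b|\le1$}. From now on we take $m_j$ equal to a fixed constant $m$.

\step5 We show that, for $\alpha$ small, no flow is controlled on $[0,\alpha]$. Otherwise we apply Step 3 with $t_j=0$ and $R_j=\lambda_j:=\alpha_j^{1/4}$, on the rescaled interval $[0,1]$. By \eqref{H0}, $mh$ is the solution of \eqref{bih} with initial datum $|x'|$. The Fourier transform of $\D|x'|=(n-1)/|x'|$ is a positive multiple of $|\xi|^{1-n}$. So $\D h(0,t)$ is a positive multiple of $\int e^{-t|\xi|^4}|\xi|^{1-n}\ud\xi$. Hence the function $w$ in \eqref{w}, with $s=0$ and $t=1$, satisfies $w(0)<0$.

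On the other hand, at time $\alpha_j$ we have $H\ge n-C\lambda_j$ for $r\le\lambda_j$. By \eqref{force}, on this part of the neck
\[
\sin\theta\ge\tfrac12(a/r)^{n-1}+(1-C\lambda_j)r .
\]
Integrating, we get $z(r,\alpha_j)\ge(1-C\lambda_j)r^2/2$ for $2a\le r\le\lambda_j$. At time zero we have $H_0\le n+Cr$, and \eqref{force} gives
\[
z(r,0)\le r^2/2+Cr^3+C\alpha_j|\log\alpha_j| .
\]
We subtract, replace $r$ by $\lambda_jr$ and divide by $m\lambda_j^3$. Since $\alpha_j|\log\alpha_j|=o(\lambda_j^3)$, we find $w(r)\ge-Cr^2$ for $0<r\le1$. This contradicts $w(0)<0$.

\step6 We select the parameter $\vartheta$. We first claim that, for $\alpha$ small,
\begin{equation}\label{exit}
\text{if a flow is controlled on $[0,t]$ and $|b(t)|=1$, then $b(t)\,b'(t)>0$.}
\end{equation}
Take a sequence of counterexamples, at times $t_j$, and apply Step 3 with $R_j=a(t_j)$. If the limit $h$ is ancient, then $mh=\kappa e^{\sigma t}\varphi+\kappa'$ by Lemma \ref{cat}. If it has a finite initial time, then by \eqref{H0} its initial datum is a multiple of $\varphi$ plus a constant. Subtracting the corresponding explicit solution and extending by zero, we reach the same conclusion. In rescaled time, $b$ converges to $\kappa e^{\sigma t}$ in $C^1$, and so $|\kappa|=1$. Since $\sigma>0$, this is a contradiction, and \eqref{exit} follows.

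We now fix $\alpha$ small and let $T$ be the maximal time of the flow with parameter $\vartheta$. Let $I_\pm$ be the set of $\vartheta\in[-1,1]$ for which $|b|$ reaches the value $1$ before the time $\min\{T,\alpha\}$, with $b=\pm1$ at the first such time. These sets are disjoint and $\pm1\in I_\pm$. They are relatively open, by \eqref{exit}, Step 4 and continuous dependence. Hence some $\vartheta$ belongs to neither of them. By Step 4 the corresponding flow is controlled up to the time $\min\{T,\alpha\}$, and by Step 5 we have $T\le\alpha$.

This flow is embedded on $[0,T)$, and $H$ and $\n H$ are bounded. By \eqref{Aneck} and scaling, $\int|A|^n$ is bounded as well. If $a(t)$ were bounded below, then \eqref{Aneck} and Lemma \ref{reg} would bound all derivatives of $A$, which is impossible. So $\liminf_{t\to T}a(t)=0$. Step 3, with $R_j=a(t_j)$, also shows that $|\D H|\le C/a$ on the waist when $\alpha$ is small. Therefore $|(a^2)'|\le C$, and $a(t)^2\le C(T-t)$. The convergence of $M_t/a(t)$ to $\mathbf K$ follows from \eqref{force}.

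Finally, for $N=3$ the curvature blows up at the origin while $\int|A|^2$ stays bounded. This disproves the conjecture of \cite{Whe26}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{selfsim}}

On the cone we have $\D Lr^w=\Pi(w)r^{w-4}$, where
\[
\Pi(w)=(w-\gamma)(w-\gamma')(w-2)(w+n-4).
\]
The meromorphic function
\[
G(w)=4^{-w}\,\frac{\Gamma\big(\frac{\gamma-w}4\big)\,\Gamma\big(\frac{2-w}4\big)\,\Gamma\big(\frac{w-p}4\big)}{\Gamma\big(\frac{w+4-\gamma'}4\big)\,\Gamma\big(\frac{w+n}4\big)}
\]
satisfies
\begin{equation}\label{rec}
G(w+4)\,\Pi(w+4)=\tfrac14(w-p)\,G(w).
\end{equation}
By Stirling's formula, $G$ decays exponentially in vertical strips. Its poles are among the points $p-4i$, which we call left poles, and the points $\gamma+4i$ and $2+4i$, which we call right poles, with $i\in\{0,1,2,\dots\}$. The two families are disjoint, since $0<p-\gamma<4$ and $0<2-p<4$.

Let $\mathscr L$ be a contour, vertical outside a compact set and oriented upwards, which has the left poles on its left and the right poles on its right. We set
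\[
U_0(r,t)=\frac1{2\pi\mathrm i}\int_{\mathscr L}G(w)\,r^w\,t^{(p-w)/4}\ud w .
\]
By \eqref{rec},
\[
\bd_tU_0=-\frac1{2\pi\mathrm i}\int_{\mathscr L+4}G(w)\Pi(w)\,r^{w-4}\,t^{(p-w)/4}\ud w .
\]
Again by \eqref{rec}, the poles of $G\Pi$ are among the points $p-4i$, $\gamma+4+4i$ and $6+4i$. The contours $\mathscr L$ and $\mathscr L+4$ separate these points in the same way. So we may replace $\mathscr L+4$ by $\mathscr L$, and this gives $\bd_tU_0=-\D LU_0$.

Let $w_0=-17/8\in(p-4,\gamma)$ and $w_1=15/8\in(p,2)$. Moving the contour to the line $\operatorname{Re}w=w_0$ we cross only the pole $p$. Moving it to the line $\operatorname{Re}w=w_1$ we cross only the pole $\gamma$. Hence
\begin{align*}
U_0&=\big(\operatorname{Res}_pG\big)\,r^p+O\big(r^{w_0}t^{(p-w_0)/4}\big),\\
U_0&=-\big(\operatorname{Res}_\gamma G\big)\,r^\gamma t^{(p-\gamma)/4}+O\big(r^{w_1}t^{(p-w_1)/4}\big),
\end{align*}
and both expansions can be differentiated in $r$. Using the first for $r^4\ge t$ and the second for $r^4\le t$, and recalling that $Lr^\gamma=0$, we get $|LU_0|\le Cr^{p-2}$.

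It remains to compute the signs of the residues. Both contain the factor $\Gamma(\frac{\gamma-p}4)$, which is negative because $-1<\frac{\gamma-p}4<0$. The singular Gamma factor has residue $4$ at $w=p$ and residue $-4$ at $w=\gamma$. All the other factors are positive. Thus $\operatorname{Res}_pG<0<\operatorname{Res}_\gamma G$, and $U=U_0/|\operatorname{Res}_pG|$ has the required properties.\qed

\end{document}
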